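\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Hn}{\mathbb H^n}
\newcommand{\J}{\mathcal J}
\newcommand{\B}{\mathcal B}
\newcommand{\PP}{\mathcal P}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\BMO}{\mathrm{BMO}}

\begin{document}

\title{Duality, annuli and quasiconformal Jacobians on Heisenberg groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The quasiconformal Jacobian problem asks which weights are comparable to the Jacobian of a quasiconformal map. In a Heisenberg group $\Hn$ such a map has to preserve the contact structure. The best known positive result, due to Austin, concerns logarithmic potentials of small mass in $\mathbb H^1$.

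Let $Q=2n+2$. We prove, for every $n$, that $e^{Qw}$ is comparable to a quasiconformal Jacobian whenever the horizontal gradient of $w$ is in $L^Q$, or $w$ is in a critical Besov space. We also determine all the quasilogarithmic potentials with this property. For the logarithmic potential of a finite signed measure, the condition is that the total mass and the mass of each point be less than $1$. This settles a conjecture of Austin, with two corrections that are shown to be necessary, and gives the sharp criterion for the corresponding conformal sub-Riemannian metric to be bi-Lipschitz equivalent to the standard one. The proofs combine $L^1$--$L^\infty$ duality with cut-offs on annuli, following the method of Baldi, Franchi and Pansu for bounded primitives of Rumin forms.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Euclidean spaces and the Jacobian problem}

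David and Semmes \cite{DS} asked for which weights $\omega$ on $\R^N$ there is a quasiconformal map $f:\R^N\to\R^N$ whose Jacobian satisfies
\[
C^{-1}\omega\le J_f\le C\omega\qquad\text{a.e.}
\]
When $\omega=e^{Nu}$ is continuous, this amounts to asking whether the metric $e^{2u}dx^2$ is bi-Lipschitz equivalent to the flat one. By Gehring's theorem, $\omega$ must be an $A_\infty$ weight. This is far from sufficient, as the examples of Semmes \cite{Semmes}, Laakso \cite{Laakso} and Bishop \cite{Bishop} show.

Two classes of functions $u$ are at the center of the positive results. Bonk, Heinonen and Saksman treated functions on the plane with $\nabla u\in L^2$ in \cite{BHS1}, and logarithmic potentials of small mass in every dimension in \cite{BHS2}. Wang \cite{Wang} then reached the sharp bound on the mass, with applications to $Q$-curvature.

\subsection{Heisenberg groups and contact maps}

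Let $\Hn$ be the Heisenberg group of dimension $2n+1$, with its Kor\'anyi distance $d$ and its homogeneous dimension $Q=2n+2$. A quasiconformal map of $\Hn$ preserves the horizontal distribution, so its components are tied by a nonlinear differential system. Such maps cannot be added, averaged or mollified, and no measurable Riemann mapping theorem is available to produce them.

The main source of examples is the flow method of Kor\'anyi and Reimann \cite{KR}. A contact vector field is generated by one function $\phi$, and its infinitesimal distortion is a matrix $M_\phi$ of second order horizontal derivatives of $\phi$. In order to multiply a Jacobian by $e^{Qsw}$ to first order in $s$, it suffices to find $\phi$ such that
\begin{equation}\label{linear}
M_\phi-w\,\mathrm{Id}\in L^\infty .
\end{equation}
This is an overdetermined system, to be solved up to a bounded error, for a datum $w$ that just fails to be bounded.

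Bourgain and Brezis \cite{BB} discovered that problems of this kind can be solved for the exterior differential. Baldi, Franchi and Pansu \cite{BFP} solved them for Rumin's complex on $\Hn$: in degree $h\ge2$, exact forms in $L^Q$ (in $L^{Q/2}$ if $h=n+1$) have bounded primitives. Their argument has two steps. The Hahn--Banach theorem turns the $L^\infty$ estimate into an $L^1$ inequality. Then the primitive is localized by a cut-off on an annulus, at the price of a loss on the domain. We shall adapt both steps to the nonlinear problem behind \eqref{linear}.

\subsection{Weights and potentials: precise definitions}

Let $\eta$ be an increasing homeomorphism of $[0,\infty)$. A homeomorphism $f$ of $\Hn$ is \emph{$\eta$-quasisymmetric} if, for distinct points $x,a,b$,
\[
d(f(x),f(a))\le\eta\Big(\frac{d(x,a)}{d(x,b)}\Big)\,d(f(x),f(b)).
\]
These are exactly the quasiconformal maps of $\Hn$ (see Section \ref{qc}). We write $J_f$ for the volume derivative of $f$, $\rho(x)=d(0,x)$, and $u_B$ for the mean of $u$ on a ball $B$.

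\begin{definition}
We denote by $\J(\eta,C)$ the set of measurable functions $u:\Hn\to\R$ for which there is an $\eta$-quasisymmetric homeomorphism $f$ of $\Hn$ with
\[
C^{-1}e^{Qu}\le J_f\le Ce^{Qu}\qquad\text{a.e.}
\]
The union of all the sets $\J(\eta,C)$ is denoted by $\J$.
\end{definition}

\begin{definition}\label{critical}
A function $w\in L^1_{\mathrm{loc}}(\Hn)$ is \emph{critical} if one of the following quantities is finite:
\[
\|\nabla_Hw\|_{L^Q},\qquad
\Big(\iint\frac{|w(x)-w(y)|^p}{d(x,y)^{2Q}}\,dx\,dy\Big)^{1/p}\quad\text{for some }p\in(Q,\infty).
\]
That quantity is denoted by $[w]$. In the first case we set $p=Q+1$.
\end{definition}

\begin{definition}
If $\mu$ is a signed Borel measure of finite total variation $\|\mu\|$, its \emph{logarithmic potential} is
\[
\Lambda_\mu(x)=\int\log\frac{1+\rho(y)}{d(x,y)}\,d\mu(y).
\]
If $g$ is quasiconformal, $\Lambda_\mu\circ g$ is called a \emph{quasilogarithmic potential}.
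\end{definition}

The factor $1+\rho(y)$ only adds a constant when $\mu$ has a logarithmic moment, and it makes that assumption unnecessary.

Finally, for a continuous function $u$, let $d_u$ be the Carnot--Carath\'eodory distance in which a horizontal curve $\gamma$ has length $\int e^{u(\gamma)}|\dot\gamma|$. Thus $d_0$ is the standard one.

\subsection{State of the art}

The problem was first studied outside Euclidean spaces by Austin, who proved the following.

\begin{theorem}[Austin \cite{Austin}]\label{austin}
Let $n=1$, and let $\mu$ have a logarithmic moment.
\begin{itemize}
\item[i)] If $g$ is quasiconformal and $\|\mu\|$ is small enough in terms of the dilatation of $g$, then $\Lambda_\mu\circ g\in\J$.
\item[ii)] If $\|\mu\|$ is small enough and $u=\Lambda_\mu$ is continuous, then $d_u$ is bi-Lipschitz equivalent to $d_0$.
\end{itemize}
\end{theorem}

In \cite[Section 1.3]{Austin} it is conjectured that smallness in i) can be replaced by $\|\mu\|<\infty$ and $\mu(\mathbb H^1)<1$. (The threshold is written $2$ there, because the weight is $e^{2\Lambda_\mu}$.) The sub-Riemannian counterpart of the sharp bi-Lipschitz theorem of Bonk, Heinonen, Saksman and Wang is stated there as a goal.

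The motivation comes from the $Q'$-curvature of CR geometry. In that context Wang and Yang \cite{WY1,WY2} obtained isoperimetric and Sobolev--Poincar\'e inequalities for such weights on $\mathbb H^1$, without constructing a map. We are not aware of an earlier result for critical functions in any $\Hn$.

\subsection{Main results and sketch of the proofs}

Throughout, $n\ge1$ is arbitrary. The first theorem says that critical functions are never an obstruction.

\begin{theorem}\label{thmA}
If $u\in\J(\eta,C)$ and $w$ is critical, then $u+w\in\J(\eta',C')$. Here $\eta'$ depends only on $n$ and $\eta$, and $C'$ depends only on $n,\eta,C,p$ and $[w]$.

In particular, $e^{Qw}$ is comparable to a quasiconformal Jacobian whenever $\nabla_Hw\in L^Q(\Hn)$.
\end{theorem}

The second one solves the Jacobian problem completely for quasilogarithmic potentials.

\begin{theorem}\label{thmB}
Let $g$ be an $\eta$-quasisymmetric homeomorphism of $\Hn$, let $\|\mu\|\le m$, and put $u=\Lambda_\mu\circ g$. The following are equivalent:
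\begin{itemize}
\item[i)] $u\in\J$;
\item[ii)] $e^{Qu}$ is an $A_\infty$ weight;
\item[iii)] there are $\alpha\in[0,1)$ and $A\ge0$ such that
\begin{equation}\label{slope}
u_{B(x,r)}-u_{B(x,R)}\le\alpha\log\frac Rr+A\qquad\text{for all $x\in\Hn$ and $0<r<R$.}
\end{equation}
\end{itemize}
If iii) holds, then $u\in\J(\eta',C')$ with $\eta',C'$ depending only on $n,\eta,m,\alpha,A$.
\end{theorem}

\begin{corollary}\label{corC}
Let $\mu$ be a finite signed measure. Then $\Lambda_\mu\in\J$ if and only if
\[
\mu(\Hn)<1\qquad\text{and}\qquad\mu(\{x\})<1\quad\text{for every }x\in\Hn .
\]
If $\mu^+(\Hn)\le\alpha<1$ and $\|\mu\|\le m$, the constants depend only on $n,\alpha,m$.
\end{corollary}

\begin{corollary}\label{corD}
Let $u:\Hn\to\R$ be continuous.
\begin{itemize}
\item[i)] If $u$ is critical, then $(\Hn,d_u)$ is bi-Lipschitz equivalent to $(\Hn,d_0)$, with a constant depending only on $n,p,[u]$.
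\item[ii)] If $u=\Lambda_\mu$ a.e., then $(\Hn,d_u)$ is bi-Lipschitz equivalent to $(\Hn,d_0)$ if and only if $\mu(\Hn)<1$. If $\mu^+(\Hn)\le\alpha<1$ and $\|\mu\|\le m$, the constant depends only on $n,\alpha,m$.
\end{itemize}
\end{corollary}

\begin{remark}
Read literally, the conjecture of \cite{Austin} needs two corrections.

First, atoms matter. If $x\neq0$, the measure $\mu=\delta_0-\delta_x$ has total mass $0$, but $e^{Q\Lambda_\mu}$ is not locally integrable.

Second, the threshold depends on $g$. Corollary \ref{corC} with $\mu=-\delta_0$ gives a quasiconformal $g$ with $\rho\circ g$ comparable to $\rho^2$. Then $\Lambda_{\delta_0/2}\circ g$ differs from $\Lambda_{\delta_0}\notin\J$ by a bounded function.

Corollary \ref{corC} is the corrected statement for $g=\mathrm{id}$, and Theorem \ref{thmB} is the corrected statement for every $g$.
\end{remark}

\begin{remark}
The function $-\log\rho\notin\J$ has its horizontal gradient in $L^{Q,\infty}$, so $L^Q$ cannot be replaced by weak $L^Q$ in Theorem \ref{thmA}. We do not characterize the whole class $\J$.
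\end{remark}

The theorems of \cite{BFP} cannot be applied as they stand. The operator $\phi\mapsto M_\phi$ is not Rumin's differential, and along the flow the datum $w$ gets composed with an unknown quasiconformal map. We therefore use duality to obtain a statement that survives such compositions. Up to a bounded function, $w$ is approximated by sums $\sum c_i\one_{B_i}$ of indicator functions of balls such that
\[
\sum|c_i|\,\one_{LB_i\setminus B_i}\quad\text{is uniformly small,}
\]
where the loss on the domain $L$ is as large as we like. The balls may be nested to any depth, and only the annuli are constrained. On $B_i$ we solve \eqref{linear} exactly with the generator of the dilations, and we cut it off in the annulus. The errors from Leibniz' rule live on the annuli, so their sum is bounded.

Section \ref{prelim} collects the preliminaries. Section \ref{dual} contains the duality argument and the dual inequality. In Section \ref{annuli} we run the flow, obtain a general criterion (Theorem \ref{criterion}) and prove Theorem \ref{thmA}. Section \ref{radial} deals with large radial singularities. Theorem \ref{thmB} and the corollaries are proved in Sections \ref{proofB} and \ref{proofC}.

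Besides \cite{BFP}, several earlier ideas are used. Building a Jacobian by many short flows, each adapted to the map already constructed, comes from \cite{BHS2} and \cite{Austin}. Treating a concentrated part of the measure apart from a small remainder is in the spirit of \cite{Wang}. Radial stretchings of $\mathbb H^1$ appear in \cite{Miner} and \cite{BFPl}. Summing over all scales the amount by which a measure splits is an idea found in work on Bourgain--Brezis inequalities \cite{ASW,Stolyarov}.

\section{Heisenberg groups: definitions and preliminary results}\label{prelim}

We write the points of $\Hn$ as $(z,t)\in\R^{2n}\times\R$, with the product
\[
(z,t)\cdot(z',t')=\Big(z+z',\ t+t'+\tfrac12\sum_{j=1}^n(z_jz'_{j+n}-z_{j+n}z'_j)\Big).
\]
The dilations are $(z,t)\mapsto(rz,r^2t)$. We set $\rho(z,t)=(|z|^4+16t^2)^{1/4}$ and $d(x,y)=\rho(x^{-1}y)$. This distance is comparable to $d_0$, and balls have Lebesgue measure $|B(x,r)|=cr^Q$. The horizontal frame and the contact form are
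\[
W_j=\partial_{z_j}-\tfrac12z_{j+n}\partial_t,\quad
W_{j+n}=\partial_{z_{j+n}}+\tfrac12z_j\partial_t,\quad
\theta=dt-\tfrac12\sum_{j=1}^n(z_j\,dz_{j+n}-z_{j+n}\,dz_j),
\]
where $1\le j\le n$. Unless otherwise stated, constants $C$ depend only on $n$, and subscripts indicate further dependence.

\subsection{Balls and oscillations}

Balls are open. A ball $B$ has center $x_B$ and radius $r_B$, and $LB=B(x_B,Lr_B)$. We put $\osc_Bv=\fint_B|v-v_B|$ and $\|v\|_{\BMO}=\sup_B\osc_Bv$. We shall use the elementary estimates
\begin{gather}
|v_{B(x,r)}-v_{B(x,R)}|\le C\|v\|_{\BMO}\big(1+\log(R/r)\big)\qquad(r<R),\label{bmomeans}\\
\fint_{B(x,r)}\big|\log d(x',y)-\log\max\{r,d(x,y)\}\big|\,dx'\le C.\label{logmeans}
\end{gather}
By \eqref{logmeans}, $\Lambda_\mu$ is locally integrable and $\|\Lambda_\mu\|_{\BMO}\le C\|\mu\|$.

For $j\in\mathbb Z$, fix a maximal $2^{-j}$-separated set, and let $\B_j$ be the family of balls of radius $2^{1-j}$ centered at its points. Put $\B=\bigcup_j\B_j$. For $L\ge1$, a point belongs to $LB$ for at most $CL^Q$ balls $B\in\B_j$. Every ball lies in a ball of $\B$ of comparable radius, so $\|v\|_{\BMO}\le C\sup_{B\in\B}\osc_{3B}v$.

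\begin{lemma}\label{atoms}
Let $v\in\BMO$. There are functions $a_B$, $B\in\B$, vanishing outside $B$, such that for all $x,y$
\begin{equation}\label{atomlip}
|a_B(x)-a_B(y)|\le C_1\,(\osc_{3B}v)\,\min\{1,d(x,y)/r_B\},
\end{equation}
with $C_1=C_1(n)$. Moreover, there are finite families $\B^k\subset\B$ and constants $m_k$ such that $m_k+\sum_{B\in\B^k}a_B\to v$ a.e.
\end{lemma}

\begin{proof}
Let $(\chi_B)_{B\in\B_j}$ be a partition of unity by $C2^j$-Lipschitz functions with $\chi_B=0$ outside $B$. Set $v_j=\sum_{B\in\B_j}v_B\chi_B$, and
\[
a_B=\chi_B\,(v_{j+1}-v_j)\qquad(B\in\B_j).
\]
The boundedly many balls $B'\in\B_j\cup\B_{j+1}$ that meet $B$ lie in $3B$, so $|v_{B'}-v_{3B}|\le C\osc_{3B}v$. Subtracting $v_{3B}$ from $v_j$ and from $v_{j+1}$ gives \eqref{atomlip}.

Let $\B^k$ consist of the balls of $\B_j$, $-k\le j<k$, that meet $B(0,k)$, and let $m_k=v_{-k}(0)$. On $B(0,k)$ we have
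\[
m_k+\sum_{B\in\B^k}a_B=v_k-\big(v_{-k}-v_{-k}(0)\big).
\]
The first term tends to $v$ at Lebesgue points. The second is $O(k2^{-k}\|v\|_{\BMO})$.
\end{proof}

\subsection{Quasiconformal maps}\label{qc}

We recall the following facts from \cite{KR,HK1,HK2,Heinonen}.

\begin{itemize}
\item[(Q1)] A homeomorphism of $\Hn$ whose metric dilatation is everywhere at most $K$ is $\eta$-quasisymmetric, with $\eta$ depending only on $n$ and $K$. Inverses and compositions of quasisymmetric maps are quasisymmetric, quantitatively.
\item[(Q2)] If $f$ is $\eta$-quasisymmetric, then $|f(E)|=\int_EJ_f$ for every Borel set $E$, and $J_f$ is an $A_\infty$ weight with constants depending only on $n$ and $\eta$. In particular $J_{f\circ g}=(J_f\circ g)J_g$ a.e.
\item[(Q3)] Let $f_k$ be $\eta$-quasisymmetric homeomorphisms fixing $0$, with $|f_k(B(0,1))|$ bounded away from $0$ and $\infty$. Then a subsequence converges locally uniformly, together with the inverses, to an $\eta$-quasisymmetric homeomorphism.
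\end{itemize}

The only property of an $A_\infty$ weight $\omega$ that we need is the combination of the reverse H\"older and reverse Jensen inequalities \cite{ST}: there are $\delta>0$ and $C_\omega$ such that, for every ball $B$,
\begin{equation}\label{RH}
\Big(\fint_B\omega^{1+\delta}\Big)^{1/(1+\delta)}\le C_\omega\exp\fint_B\log\omega\le C_\omega\fint_B\omega .
\end{equation}

Composing with a dilation shows that $\J(\eta,C)$ is stable under the addition of constants. Adding a bounded function $b$ only multiplies $C$ by $e^{Q\|b\|_\infty}$.

\begin{lemma}\label{closure}
If $u_k\in\J(\eta,C)$ and $u_k\to u$ a.e., with $u$ real valued, then $u\in\J(\eta,C)$.
\end{lemma}

\begin{proof}
Let $f_k$ correspond to $u_k$, with $f_k(0)=0$, and put $\lambda_k=|f_k(B(0,1))|$. By \eqref{RH} and quasisymmetry, $J_{f_k}/\lambda_k$ is bounded in $L^{1+\delta}_{\mathrm{loc}}$. Its integral over $B(0,1)$ is $1$.

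If $\lambda_k\to\infty$ along a subsequence, then $J_{f_k}/\lambda_k\to0$ a.e., hence in $L^1_{\mathrm{loc}}$, which is absurd. By Fatou's lemma, $\liminf\lambda_k>0$. So by (Q3) we may assume that $f_k\to f$. Also $e^{Qu_k}\to e^{Qu}$ in $L^1_{\mathrm{loc}}$, by Vitali's theorem. For $\varphi$ continuous with compact support,
\[
\int\varphi J_{f_k}=\int\varphi\circ f_k^{-1}\longrightarrow\int\varphi\circ f^{-1}=\int\varphi J_f .
\]
Hence the inequalities pass to the limit.
\end{proof}

The next lemma is the well known analogue of a theorem of Reimann.

\begin{lemma}\label{bmo}
If $g$ is $\eta$-quasisymmetric, then $\|v\circ g\|_{\BMO}\le C_\eta\|v\|_{\BMO}$.
\end{lemma}

\begin{proof}
Given $B$, there is a ball $B'\supset g(B)$ with $|g^{-1}(B')|\le C_\eta|B|$. By H\"older's inequality, the John--Nirenberg inequality and \eqref{RH},
\[
\int_B|v\circ g-v_{B'}|\le\int_{B'}|v-v_{B'}|\,J_{g^{-1}}\le C_\eta\|v\|_{\BMO}\,|g^{-1}(B')|.\qedhere
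\]
\end{proof}

\subsection{Contact flows}

A contactomorphism is a smooth diffeomorphism $f$ with $f^*\theta=\lambda\theta$ for some function $\lambda$. We denote by $D_Hf$ the matrix of its differential on the horizontal bundle, in the frame $(W_j)$. Equivalently, $D_Hf=(W_k(z_j\circ f))_{j,k}$. Since $\det D_Hf=\lambda^n$, we have
\begin{equation}\label{jac}
J_f=|\det D_Hf|^{Q/(2n)}.
\end{equation}
If the singular values of $D_Hf$ have ratio at most $K$ everywhere, then (Q1) applies to $f$.

To a smooth function $\phi$ we associate the vector field and the $2n\times2n$ matrix
\begin{gather*}
V_\phi=\phi\,\partial_t+\sum_{j=1}^n\big((W_{j+n}\phi)\,W_j-(W_j\phi)\,W_{j+n}\big),\qquad
M_\phi=\big(W_k(V_\phi z_j)\big)_{j,k}.
\end{gather*}
Cartan's formula gives $\mathcal L_{V_\phi}\theta=(\partial_t\phi)\theta$, so the flow of $V_\phi$ consists of contactomorphisms. The entries of $M_\phi$ are second order horizontal derivatives of $\phi$. For $\phi=2t$, the field $V_\phi=\sum z_j\partial_{z_j}+2t\partial_t$ generates the dilations, and $M_\phi=\mathrm{Id}$.

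\begin{lemma}\label{flow}
Let $\phi_s$, $0\le s\le s_0$, be a smooth family of functions supported in a fixed compact set, and let $f_s$ be the flow of $V_{\phi_s}$. Suppose that, at some point $x$,
\[
|M_{\phi_s}(f_s(x))-a\,\mathrm{Id}|\le b\qquad(0\le s\le s_0)
\]
in operator norm. Then, for all $\xi\in\R^{2n}$,
\[
e^{s_0(a-b)}|\xi|\le|D_Hf_{s_0}(x)\xi|\le e^{s_0(a+b)}|\xi|.
\]
If $b=0$, then $D_Hf_{s_0}(x)=e^{s_0a}\mathrm{Id}$.
\end{lemma}

\begin{proof}
Apply $W_k$ to the identity $\partial_s(z_j\circ f_s)=(V_{\phi_s}z_j)\circ f_s$. As $f_s$ preserves the horizontal bundle, we get $\partial_sD_Hf_s=(M_{\phi_s}\circ f_s)D_Hf_s$. Both assertions follow by integration.
\end{proof}

Fix a smooth function $\psi$, compactly supported in $B(0,2)$ and equal to $2t$ on $B(0,1)$. For a ball $D$, let
\[
\phi_D(x_D\cdot(z,t))=r_D^2\,\psi(z/r_D,\,t/r_D^2).
\]
By left invariance and homogeneity, there is $C_0=C_0(n)\ge1$ such that
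\begin{equation}\label{cutoff}
M_{\phi_D}=\mathrm{Id}\ \text{ on }D,\qquad M_{\phi_D}=0\ \text{ outside }2D,\qquad|M_{\phi_D}|\le C_0 .
\end{equation}

\section{Dual formulations}\label{dual}

Let $\PP$ be the set of finitely supported probability measures on $\Hn$. The next statement plays the role that Proposition 3.1 has in \cite{BFP}.

\begin{proposition}\label{duality}
Let $B_1,\dots,B_N$ be balls, let $a_1,\dots,a_N$ be bounded functions, and let $L\ge1$, $\kappa>0$. The following are equivalent:
\begin{itemize}
\item[i)] there are $c_1,\dots,c_N\in\R$ such that $\sum_i|a_i(x)-c_i|\,\one_{LB_i}(x)\le\kappa$ for every $x$;
\item[ii)] $\sum_i\min_{c\in\R}\int_{LB_i}|a_i-c|\,d\nu\le\kappa$ for every $\nu\in\PP$.
\end{itemize}
\end{proposition}

\begin{proof}
Integration gives i) $\Rightarrow$ ii). Assume ii). Let $F(c,x)$ be the sum in i), with $c$ in the compact box $\mathcal C=\prod_i[-\sup|a_i|,\sup|a_i|]$. The sets $\{c\in\mathcal C:F(c,x)\le\kappa\}$ are compact. So it is enough to satisfy i) at finitely many given points $x_1,\dots,x_l$.

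The set
\[
U=\{\zeta\in\R^l:\text{there is $c\in\mathcal C$ with $F(c,x_j)\le\zeta_j$ for all $j$}\}
\]
is closed and convex, and it is stable under increasing a coordinate. If $(\kappa,\dots,\kappa)\notin U$, the Hahn--Banach theorem gives weights $\nu_j\ge0$ of sum $1$ such that $\min_{c\in\mathcal C}\sum_j\nu_jF(c,x_j)>\kappa$. The minimum can be taken in each $c_i$ separately, and it equals the sum in ii) for $\nu=\sum\nu_j\delta_{x_j}$. This is a contradiction.
\end{proof}

In view of \eqref{atomlip}, the quantity to be estimated is
\[
\Theta_L(B,\nu)=\inf_{y\in\Hn}\int_{LB}\min\{1,d(x,y)/r_B\}\,d\nu(x).
\]
It measures how far $\nu$ is from a point mass at the scale of $B$. The following is our dual inequality.

\begin{proposition}\label{dualineq}
Let $1<q\le2$ and $L\ge1$. For every $\nu\in\PP$,
\[
\sum_{B\in\B}\Theta_L(B,\nu)^q\le C_{L,q}.
\]
\end{proposition}

\begin{proof}
Put $\gamma=(Q+1)/(q-1)$ and $\zeta_B(x)=(1+d(x,x_B)/r_B)^{-\gamma}$. Set
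\[
m_B=\int\zeta_B\,d\nu,\qquad
I_B=\iint\zeta_B(x)\zeta_B(y)\min\{1,d(x,y)/r_B\}\,d\nu(x)\,d\nu(y).
\]
Average over $y$ with the probability $\zeta_B\nu/m_B$, and use $\one_{LB}\le(1+L)^\gamma\zeta_B$. This gives $\Theta_L(B,\nu)\le(1+L)^\gamma I_B/m_B$. Since $I_B\le m_B^2$, it follows that
\begin{equation}\label{step1}
\Theta_L(B,\nu)^q\le C_{L,q}\,m_B^{q-2}I_B .
\end{equation}

Fix $x\neq y$ in the support of $\nu$. Put
\[
F(x,y)=\nu\big(\overline B(x,d(x,y))\big),\qquad
\ell_B=1+\max\{d(x,x_B),d(y,x_B)\}/r_B .
\]
On the closed ball $\overline B(x,d(x,y))$ we have $\zeta_B\ge(3\ell_B)^{-\gamma}$, so $m_B\ge(3\ell_B)^{-\gamma}F(x,y)$. Also $\zeta_B(x)\zeta_B(y)\le\ell_B^{-\gamma}$. As $q\le2$, we obtain
\begin{equation}\label{step2}
m_B^{q-2}\zeta_B(x)\zeta_B(y)\le C_q\,\ell_B^{-Q-1}F(x,y)^{q-2}.
\end{equation}

Consider the balls of $\B$ of a given radius $r$. For $\lambda\ge1$, at most $C\lambda^Q$ of them have $\ell_B\le\lambda$, and all of them have $\ell_B\ge d(x,y)/(2r)$. So the sum of $\ell_B^{-Q-1}$ over these balls is at most $C\min\{1,r/d(x,y)\}$. Summing over dyadic $r$,
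\[
\sum_{B\in\B}\ell_B^{-Q-1}\min\{1,d(x,y)/r_B\}\le C .
\]
Together with \eqref{step1} and \eqref{step2}, this yields
\[
\sum_{B\in\B}\Theta_L(B,\nu)^q\le C_{L,q}\iint F(x,y)^{q-2}\,d\nu(y)\,d\nu(x).
\]
For fixed $x$, we have $\nu\{y:F(x,y)\le s\}\le s$ for all $s$. Hence the inner integral is at most $\int_0^1s^{q-2}ds=1/(q-1)$.
\end{proof}

This will be paired with the following standard estimate (compare \cite{BS}).

\begin{lemma}\label{lp}
If $w$ is critical, then $\sum_{B\in\B}(\osc_{3B}w)^p\le C_p[w]^p$.
\end{lemma}

\begin{proof}
In the Besov case, we have
\[
(\osc_{3B}w)^p\le Cr_B^{-2Q}\iint_{3B\times3B}|w(x)-w(y)|^p\,dx\,dy
\]
and $\sum_Br_B^{-2Q}\one_{3B}(x)\one_{3B}(y)\le Cd(x,y)^{-2Q}$. The claim follows.

In the Sobolev case, let $h$ be the Hardy--Littlewood maximal function of $|\nabla_Hw|$. By the Poincar\'e inequality \cite{Jerison}, $\osc_{3B}w\le Cr_B\inf_Bh$. Therefore, for $\tau>0$,
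\[
\#\{B\in\B:\osc_{3B}w>\tau\}\le C\sum_{j\in\mathbb Z}2^{jQ}\big|\{h>2^j\tau/C\}\big|\le C\tau^{-Q}\int h^Q\le C\tau^{-Q}[w]^Q .
\]
In particular the set is empty if $\tau>C[w]$. As $p>Q$, integration in $\tau$ concludes the proof.
\end{proof}

\section{Cut-offs on annuli and proof of Theorem \ref{thmA}}\label{annuli}

Given $\eta$, we use (Q1) to fix $\eta^*$ with the following property. If $g$ is $\eta$-quasisymmetric, and $\Phi$ is a contactomorphism such that the singular values of $D_H\Phi$ have ratio at most $e^2$, then $\Phi\circ g$ is $\eta^*$-quasisymmetric. We then fix $L(\eta)\ge2$ such that
\[
\eta^*\big(1/L(\eta)\big)\le1/8 .
\]

\begin{proposition}\label{construction}
Let $g$ be $\eta$-quasisymmetric and $L=L(\eta)$. Let $v=\sum_{i=1}^Nc_i\one_{B_i}$, where the $B_i$ are balls and
\begin{equation}\label{overlap}
\sum_i|c_i|\,\one_{LB_i\setminus B_i}\le1/C_0\qquad\text{everywhere.}
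\end{equation}
Then there is an $\eta^*$-quasisymmetric homeomorphism $f$ such that
\[
e^{Q(v-1)}J_g\le J_f\le e^{Q(v+1)}J_g\qquad\text{a.e.}
\]
\end{proposition}

\begin{proof}
For $s\in[0,1]$, say that a contactomorphism $\Phi$ is \emph{$s$-admissible} if
\begin{equation}\label{adm}
e^{s(v(x)-1)}|\xi|\le|D_H\Phi(g(x))\xi|\le e^{s(v(x)+1)}|\xi|\qquad\text{for all $x$ and $\xi$.}
\end{equation}
The identity is $0$-admissible. If $\Phi$ is $1$-admissible, then $f=\Phi\circ g$ has the required properties, by \eqref{jac} and (Q2). So it suffices to find an integer $k$ such that, for $s\le1-1/k$, an $s$-admissible map produces an $(s+1/k)$-admissible one.

Let $\Phi$ be $s$-admissible. Then $h=\Phi\circ g$ is $\eta^*$-quasisymmetric. Let $x_i$ be the center of $B_i$, and put
\[
R_i=\max_{x\in\overline{B_i}}d(h(x_i),h(x)),\qquad D_i=B(h(x_i),2R_i),\qquad\phi=\sum_ic_i\,\phi_{D_i}.
\]
By the choice of $L$,
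\begin{equation}\label{margins}
d(h(x_i),h(x))\le R_i\ \text{ if }x\in B_i,\qquad d(h(x_i),h(x))\ge8R_i\ \text{ if }x\notin LB_i .
\end{equation}

By \eqref{adm}, $\Phi$ is bi-Lipschitz with a constant depending only on $n$ and $\sup|v|$. Hence the $R_i$ stay in a compact subset of $(0,\infty)$, and the distances $d(h(x_1),h(x_i))$ stay bounded, independently of $s$ and $\Phi$. After a left translation, the fields $V_\phi$ are thus uniformly bounded and supported in a fixed compact set. So there is $k$, independent of $s$ and $\Phi$, such that the flow $\Psi_\tau$ of $V_\phi$ moves every point by less than $\min_iR_i$ for $0\le\tau\le1/k$.

For these $\tau$, \eqref{margins} shows that $\Psi_\tau(h(x))\in D_i$ if $x\in B_i$, and that $\Psi_\tau(h(x))\notin2D_i$ if $x\notin LB_i$. By \eqref{cutoff} and \eqref{overlap},
\[
\big|M_\phi(\Psi_\tau(h(x)))-v(x)\mathrm{Id}\big|\le C_0\sum_i|c_i|\,\one_{LB_i\setminus B_i}(x)\le1 .
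\]
By Lemma \ref{flow} and the chain rule, $\Psi_{1/k}\circ\Phi$ is $(s+1/k)$-admissible.
\end{proof}

The number of steps depends on the family of balls, but the final estimate does not. Combining this with duality gives the criterion on which both main theorems rest. Put $\kappa_0=1/(C_0C_1)$.

\begin{theorem}\label{criterion}
Let $u\in\J(\eta,C_*)$, $L=L(\eta)$ and $v\in\BMO$. Suppose that there is a family $\mathcal F\subset\B$ such that $\sum_{B\in\mathcal F}\osc_{3B}v\le E<\infty$ and
\begin{equation}\label{dualcond}
\sum_{B\in\B\setminus\mathcal F}(\osc_{3B}v)\,\Theta_L(B,\nu)\le\kappa_0\qquad\text{for every }\nu\in\PP .
\end{equation}
Then $u+v\in\J(\eta^*,C_*e^{Q(2+C_1E)})$.
\end{theorem}

\begin{proof}
Take $a_B$, $\B^k$ and $m_k$ from Lemma \ref{atoms}. Choosing $c=a_B(y)$ and using \eqref{atomlip}, we get
\[
\min_c\int_{LB}|a_B-c|\,d\nu\le C_1(\osc_{3B}v)\,\Theta_L(B,\nu).
\]
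By \eqref{dualcond} and Proposition \ref{duality}, there are numbers $c_B$, $B\in\B^k\setminus\mathcal F$, such that
\[
\sum_{B\in\B^k\setminus\mathcal F}|a_B-c_B|\,\one_{LB}\le1/C_0 .
\]
Since $a_B$ vanishes outside $B$, this has two consequences. The function $\tilde v=\sum c_B\one_B$ satisfies \eqref{overlap}, and it differs from $\sum_{\B^k\setminus\mathcal F}a_B$ by at most $1$. The terms with $B\in\mathcal F$ add up to at most $C_1E$ in absolute value.

Apply Proposition \ref{construction} to $\tilde v$ and to the map $g$ that corresponds to $u$. We find
\[
u+m_k+\sum_{B\in\B^k}a_B\in\J\big(\eta^*,C_*e^{Q(2+C_1E)}\big)
\]
for every $k$. Lemma \ref{closure} finishes the proof.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thmA}}]
By Lemma \ref{lp}, $w\in\BMO$ and $S:=\sum_B(\osc_{3B}w)^p\le C_p[w]^p$. For $\delta>0$, let $\mathcal F=\{B\in\B:\osc_{3B}w>\delta\}$. Then
\[
\sum_{B\in\mathcal F}\osc_{3B}w\le\delta^{1-p}S,\qquad
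\sum_{B\notin\mathcal F}(\osc_{3B}w)^{2p}\le\delta^pS .
\]
Let $L=L(\eta)$. By H\"older's inequality and Proposition \ref{dualineq} with $q=2p/(2p-1)$, the left-hand side of \eqref{dualcond} is at most $C_{L,p}(\delta^pS)^{1/(2p)}$. This is at most $\kappa_0$ for some $\delta$ depending only on $n,\eta,p,[w]$. Theorem \ref{criterion} now applies.
\end{proof}

\section{Intermediate tools: radial maps}\label{radial}

A large atom does not satisfy \eqref{dualcond}. It is handled by a flow that permutes the Kor\'anyi spheres around it.

\begin{lemma}\label{stretch}
Let $0\le\alpha<1$. Let $H\in C^\infty(\R)$ satisfy $H'\ge-\alpha$ and $|H'|+|H''|\le\beta$. Suppose that $H$ is constant on $(-\infty,a]$ and zero on $[b,\infty)$, and put $u=H(\log d(x_0,\cdot))$. Then there is a contactomorphism $f$, equal to the identity outside $B(x_0,e^b)$, such that
\begin{itemize}
\item[i)] $e^{u-C_{\alpha,\beta}}|\xi|\le|D_Hf\,\xi|\le e^{u+C_{\alpha,\beta}}|\xi|$ everywhere;
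\item[ii)] $D_Hf=e^u\,\mathrm{Id}$ outside the annulus $\{e^a<d(x_0,\cdot)<e^b\}$.
\end{itemize}
\end{lemma}

\begin{proof}
We may take $x_0=0$. For $0\le s\le1$, the map $\Gamma_s(\sigma)=\sigma+sH(\sigma)$ is a diffeomorphism of $\R$ with $\Gamma_s'\ge1-\alpha$. So $\omega_s=H\circ\Gamma_s^{-1}$ satisfies $|\omega_s'|+|\omega_s''|\le C_{\alpha,\beta}$. The function
\[
\phi_s=2t\,\omega_s(\log\rho)
\]
is smooth and vanishes where $\rho\ge e^b$. Let $f_s$ be the flow of $V_{\phi_s}$. Leibniz' rule gives
\[
V_{\phi_s}=\omega_s(\log\rho)\,V_{2t}+\frac{2t\,\omega_s'(\log\rho)}{\rho}\sum_{j=1}^n\big((W_{j+n}\rho)W_j-(W_j\rho)W_{j+n}\big).
\]
The last sum annihilates $\rho$, and $V_{2t}\rho=\rho$. Hence $V_{\phi_s}\log\rho=\omega_s(\log\rho)$. As $\partial_s\Gamma_s=\omega_s\circ\Gamma_s$, it follows that $\log\rho\circ f_s=\Gamma_s(\log\rho)$, and therefore $\omega_s(\log\rho\circ f_s)=u$.

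By Leibniz' rule and homogeneity,
\[
|M_{\phi_s}-\omega_s(\log\rho)\,\mathrm{Id}|\le C\big(|\omega_s'|+|\omega_s''|\big)(\log\rho).
\]
The right-hand side is at most $C_{\alpha,\beta}$. It vanishes along the trajectories that start outside the annulus. Lemma \ref{flow} shows that $f=f_1$ satisfies i) and ii).
\end{proof}

In the next statement it is essential that $\eta_0$ does not depend on $N$ or $A$.

\begin{proposition}\label{finite}
Let $x_1,\dots,x_N$ be distinct points and
\[
u=\sum_{k=1}^NH_k(\log d(x_k,\cdot)),\qquad\text{where }\sum_k\Lip H_k\le\beta,\quad\beta\ge1 .
\]
If $u$ satisfies \eqref{slope} with constants $\alpha\in[0,1)$ and $A$, then $u\in\J(\eta_0,C')$. Here $\eta_0$ depends only on $n,\alpha,\beta$, and $C'$ depends only on $n,\alpha,\beta,N,A$.
\end{proposition}

\begin{proof}
We write $O(1)$ for functions bounded in terms of $n,\alpha,\beta,N,A$. For $T>0$ put
\[
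u^T(x)=\sum_kH_k(T)-\sum_k\int_{-T}^TH_k'(\sigma)\,\one_{\{d(x_k,x)<e^\sigma\}}\,d\sigma .
\]
Then $u^T\to u$ a.e. as $T\to\infty$. By Lemma \ref{closure}, it suffices to treat $u^T$ with constants independent of $T$.

\emph{Step 1: clusters.} Remove from $[-T,T]$ the open intervals of radius $5$ centered at the numbers $\log d(x_k,x_l)$, $k\ne l$. The removed length is at most $10N^2$. What remains consists of at most $N^2$ compact intervals $I=[a,b]$, at mutual distances at least $10$.

For such an interval, each distance $d(x_k,x_l)$ is either at most $e^{a-5}$ or at least $e^{b+5}$. So the first alternative is an equivalence relation on the indices. For each class $S$, choose one of its points $x_S$, and set $G_{I,S}=\sum_{k\in S}H_k$ on $I$. Extend $G_{I,S}$ to $\R$ by constants.

Let $k\in S$ and $x\in\Hn$. If $\sigma\in I$ and exactly one of $d(x_k,x)$, $d(x_S,x)$ is less than $e^\sigma$, then $|e^\sigma-d(x_S,x)|\le e^{\sigma-5}$. These $\sigma$ form a set of length at most $1$. Consequently
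\begin{equation}\label{clusters}
u^T=\text{const}+\sum_{I,S}G_{I,S}(\log d(x_S,\cdot))+O(1).
\end{equation}

\emph{Step 2: slopes.} By \eqref{logmeans},
\[
\Big|u_{B(x,r)}-\sum_kH_k\big(\log\max\{r,d(x,x_k)\}\big)\Big|\le C\beta .
\]
Take $x=x_S$ and $r=e^\sigma$ with $\sigma\in I$. The terms with $k\notin S$ do not depend on $\sigma$, and the others add up to $G_{I,S}(\sigma)$. So \eqref{slope} gives
\[
G_{I,S}(\sigma')-G_{I,S}(\sigma)\le\alpha(\sigma-\sigma')+A+C\beta\qquad(a\le\sigma'\le\sigma\le b).
\]
Hence the function
\[
\sigma\mapsto\max_{a\le\sigma'\le\sigma}\big(G_{I,S}(\sigma')-\alpha(\sigma-\sigma')\big)
\]
differs from $G_{I,S}$ by at most $A+C\beta$ on $I$. Its derivative lies in $[-\alpha,\beta]$.

Extend this function by constants, convolve it with a fixed mollifier supported in $[-1,1]$, and subtract its value at $+\infty$. The result $H_{I,S}$ satisfies the hypotheses of Lemma \ref{stretch}, with $a-1$, $b+1$, $C\beta$ in place of $a$, $b$, $\beta$. Moreover \eqref{clusters} still holds with $H_{I,S}$ in place of $G_{I,S}$.

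\emph{Step 3: composition.} Number the pairs $(I,S)$ from $1$ to $l$, with the intervals $I$ in decreasing order. For the $j$-th pair, let
\[
u_j=H_{I,S}(\log d(x_S,\cdot)),\qquad B_j=B(x_S,e^{b+1}),\qquad B_j'=B(x_S,e^{a-1}),
\]
and let $f_j$ be given by Lemma \ref{stretch}. By the separation properties of Step 1, if $i<j$ then $B_j$ is either contained in $B_i'$ or disjoint from $B_i$. In particular $u_i$ is constant on $B_j$.

Put $F_j=f_1\circ\dots\circ f_j$ and $U_j=u_1+\dots+u_j$. We claim that
\[
e^{U_j-C_{\alpha,\beta}}|\xi|\le|D_HF_j\,\xi|\le e^{U_j+C_{\alpha,\beta}}|\xi|,
\]
and that $D_HF_j=e^{U_j}\mathrm{Id}$ outside $\bigcup_{i\le j}(B_i\setminus B_i')$. Assume this for $j-1$. Outside $B_j$ nothing changes. On $B_j$, which $f_j$ maps onto itself, $D_HF_{j-1}$ is the constant matrix $e^{U_{j-1}}\mathrm{Id}$. So $D_HF_j=e^{U_{j-1}}D_Hf_j$ there, and the claim follows from Lemma \ref{stretch}, with the same constant.

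Thus the dilatation of $F_l$ is bounded in terms of $n,\alpha,\beta$. By \eqref{jac} and \eqref{clusters}, $\log J_{F_l}=Qu^T+\text{const}+O(1)$. This proves the proposition.
\end{proof}

\section{Proof of Theorem \ref{thmB}}\label{proofB}

We first split a potential into finitely many radial functions, a function that is small in the dual sense, and a bounded function.

\begin{proposition}\label{split}
Let $\|\mu\|\le m$ and $0<\eps<1$. Then
\[
\Lambda_\mu=\sum_{k=1}^Nh_k(\log d(y_k,\cdot))+v+b\qquad\text{a.e.,}
\]
where the points $y_k$ are distinct and
\begin{itemize}
\item[i)] $N\le m/\eps+2$, $\ \sum_k\Lip h_k\le m$, and $|b|\le m\log(4/\eps)$;
\item[ii)] for every $L\ge1$ and $\nu\in\PP$,
\[
\sum_{B\in\B}(\osc_{3B}v)\,\Theta_L(B,\nu)\le C_L(1+m)\eps;
\]
\item[iii)] $\|v\|_{\BMO}\le C(1+m)\eps$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\tilde\mu=|\mu|+2\eps\delta_0$ and
\[
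\ell(y)=\sup\{r\ge0:\tilde\mu(B(y,r))\le\eps\}.
\]
The function $\ell$ is $1$-Lipschitz, and $\ell\le\rho$. The open ball $B(y,\ell(y))$ has $\tilde\mu$-measure at most $\eps$. The closed ball $D(y)=\overline B(y,\ell(y))$, which is a point if $\ell(y)=0$, has $\tilde\mu$-measure at least $\eps$.

\emph{Step 1: the points $y_k$.} Call $y$ eligible if $D(y)$ misses the balls $D(y_k)$ already chosen. At each step, choose an eligible point at which $\ell$ is at most twice its infimum over the eligible points.

This is possible also when the infimum is $0$. Indeed, suppose $\ell(y^j)\to0$ with $y^j$ eligible. Since $\tilde\mu$ is finite, some point $y$ lies in infinitely many $D(y^j)$. Then $\ell(y)=0$ and $y$ is eligible.

The chosen balls are disjoint, so the process stops after $N\le m/\eps+2$ steps. Given any $y$, let $k$ be the first index such that $D(y_k)$ meets $D(y)$. Then $\ell(y_k)\le2\ell(y)$, so $d(y,y_k)\le3\ell(y)$. Hence $\Hn$ has a Borel partition into sets $E_k$ on which $d(\cdot,y_k)\le3\ell$.

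\emph{Step 2: the decomposition.} Put $v_y(x)=\log^+\big(\eps\ell(y)/d(x,y)\big)$, and
\[
v=\int v_y\,d\mu(y),\qquad h_k(\sigma)=\int_{E_k}\log\frac{1+\rho(y)}{\max\{e^\sigma,\ell(y)\}}\,d\mu(y).
\]
The last integrand is bounded in $y$, because $d(y,y_k)/3\le\ell(y)\le\rho(y)$ on $E_k$. Clearly $\Lip h_k\le|\mu|(E_k)$. We have
\[
\log\frac{1+\rho(y)}{d(x,y)}=v_y(x)+\log\frac{1+\rho(y)}{\max\{d(x,y),\eps\ell(y)\}} .
\]
For $y\in E_k$, the ratio of $\max\{d(x,y),\eps\ell(y)\}$ to $\max\{d(x,y_k),\ell(y)\}$ lies in $[\eps/4,4]$. Integrating in $y$ gives the decomposition and i).

\emph{Step 3: the dual estimate.} Use the point $y$ itself in the infimum that defines $\Theta_L$. Since $\osc_{3B}v\le\int\osc_{3B}v_y\,d|\mu|(y)$, the sum in ii) is at most $\iint\Sigma(x,y)\,d|\mu|(y)\,d\nu(x)$, where
\[
\Sigma(x,y)=\sum_{B\in\B,\ x\in LB}(\osc_{3B}v_y)\min\{1,d(x,y)/r_B\}.
\]
We have $\Sigma(x,x)=0$. Let $\Delta=d(x,y)>0$ and $R=\eps\ell(y)$. We claim that
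\begin{equation}\label{Sigma}
\Sigma(x,y)\le C_L\min\{1,R/\Delta\}.
\end{equation}
At most $CL^Q$ balls of each radius occur in the sum. By \eqref{logmeans}, and since $\int v_y=CR^Q$, we have $\osc_{3B}v_y\le C\min\{1,R/r_B\}$. So the balls with $r_B\ge\Delta/(2L+6)$ contribute at most
\[
C_L\min\{1,R/\Delta\}\sum_{r\text{ dyadic},\ r\ge\Delta/(2L+6)}\Delta/r\le C_L\min\{1,R/\Delta\}.
\]
For the other balls, $3B\subset B(x,\Delta/2)$. On this set $v_y$ is $(2/\Delta)$-Lipschitz, and it vanishes if $\Delta\ge2R$. So these balls contribute at most $C_L$, and nothing if $\Delta\ge2R$. This proves \eqref{Sigma}.

Now fix $x$. The ball $B(x,\ell(x))$ has $|\mu|$-measure at most $\eps$. If $y$ lies outside it, then $\ell(y)\le\ell(x)+\Delta\le2\Delta$, so $R/\Delta\le2\eps$. Thus $\int\Sigma(x,y)\,d|\mu|(y)\le C_L(\eps+2m\eps)$, which gives ii).

Finally, given $B\in\B$, let $\nu$ give mass $1/2$ to $x_B$ and to a point at distance $r_B/2$ from $x_B$. Then $\Theta_1(B,\nu)\ge1/4$. So ii) implies $\osc_{3B}v\le C(1+m)\eps$, and iii) follows.
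\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thmB}}]
By Lemma \ref{bmo}, $u\in\BMO$, so the means in \eqref{slope} make sense. The implication i) $\Rightarrow$ ii) is (Q2).

Assume ii). Jensen's inequality and \eqref{RH} for $\omega=e^{Qu}$ give
\[
\exp\big(Qu_{B(x,r)}\big)\le\Big(\fint_{B(x,r)}\omega^{1+\delta}\Big)^{\frac1{1+\delta}}\le C_\omega\Big(\frac Rr\Big)^{\frac Q{1+\delta}}\exp\big(Qu_{B(x,R)}\big).
\]
This is iii), with $\alpha=1/(1+\delta)$.

Assume now iii). We fix the constants in the following order.
\begin{itemize}
\item Put $\alpha'=(1+\alpha)/2$ and $\beta=1+m\log\eta(e)$.
\item Let $\eta_0$ be given by Proposition \ref{finite} for $\alpha'$ and $\beta$.
\item Let $\eta_1$ be such that $f_0\circ g^{-1}$ is $\eta_1$-quasisymmetric whenever $f_0$ is $\eta_0$-quasisymmetric, and put $L=L(\eta_1)$.
\item Apply Proposition \ref{split} with $\eps$ so small that $v$ satisfies \eqref{dualcond} with $\mathcal F=\emptyset$, and that
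\begin{equation}\label{smallslope}
|(v\circ g)_{B(x,r)}-(v\circ g)_{B(x,R)}|\le(\alpha'-\alpha)\big(1+\log(R/r)\big)\qquad(r<R).
\end{equation}
\end{itemize}
The last requirement can be met by Proposition \ref{split} iii), Lemma \ref{bmo} and \eqref{bmomeans}. All these choices depend only on $n,\eta,m,\alpha$.

Let $x_k=g^{-1}(y_k)$. For $j\in\mathbb Z$ put
\[
\Gamma_k(j)=\log\max\{d(y_k,g(x)):d(x_k,x)\le e^j\},
\]
and interpolate linearly between the integers. By quasisymmetry, $\Lip\Gamma_k\le\log\eta(e)$ and
\[
|\log d(y_k,g(x))-\Gamma_k(\log d(x_k,x))|\le C_\eta .
\]
Set $H_k=h_k\circ\Gamma_k$ and $u_0=\sum_kH_k(\log d(x_k,\cdot))$. Then $\sum_k\Lip H_k\le\beta$ and
\begin{equation}\label{final}
|u-u_0-v\circ g|\le m\log(4/\eps)+C_\eta m\qquad\text{a.e.}
\end{equation}

By \eqref{slope}, \eqref{smallslope} and \eqref{final}, the function $u_0$ satisfies \eqref{slope} with $\alpha'$ and a controlled additive constant. Proposition \ref{finite} gives an $\eta_0$-quasisymmetric $f_0$ with $J_{f_0}$ comparable to $e^{Qu_0}$.

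The map $h=f_0\circ g^{-1}$ is $\eta_1$-quasisymmetric, so $Q^{-1}\log J_h\in\J(\eta_1,1)$. By Theorem \ref{criterion}, there is an $\eta_1^*$-quasisymmetric $F$ with $J_F$ comparable to $J_he^{Qv}$. Then $J_{F\circ g}=(J_F\circ g)J_g$ is comparable to
\[
(J_h\circ g)\,J_g\,e^{Q\,v\circ g}=J_{f_0}\,e^{Q\,v\circ g}.
\]
By \eqref{final}, this is comparable to $e^{Qu}$. All the constants depend only on $n,\eta,m,\alpha,A$.
\end{proof}

\section{Proofs of Corollaries \ref{corC} and \ref{corD}}\label{proofC}

\begin{proof}[{\bf Proof of Corollary \ref{corC}}]
Let $u=\Lambda_\mu$. By \eqref{logmeans} and Fubini's theorem,
\begin{equation}\label{massformula}
\Big|u_{B(x,r)}-u_{B(x,R)}-\int_r^R\mu(B(x,s))\,\frac{ds}s\Big|\le C\|\mu\|.
\end{equation}
If $u\in\J$, then \eqref{slope} holds. Dividing by $\log(R/r)$ and letting $r\to0$, or $R\to\infty$, we get $\mu(\{x\})\le\alpha<1$ and $\mu(\Hn)\le\alpha<1$.

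If $\mu^+(\Hn)\le\alpha<1$, then \eqref{massformula} gives \eqref{slope} with $A=Cm$, and Theorem \ref{thmB} yields the uniform statement.

Assume finally that the total mass and all the atoms are less than $1$. As $\mu$ is finite, they are all at most some $\alpha_0\in[0,1)$. Let $\eps=(1-\alpha_0)/2$ and $\alpha=\alpha_0+\eps$.

There is $r_0>0$ such that $\mu(B(x,s))\le\alpha$ for all $x$ and all $s\le r_0$. Indeed, outside a finite set the atoms have total variation less than $\eps/2$. A small ball contains at most one point of that set, and the non-atomic part of $|\mu|$ is uniformly small on small balls.

Choose $R_0$ with $|\mu|(\Hn\setminus B(0,R_0))\le\eps$. If $|s-\rho(x)|>R_0$, then $B(x,s)$ either contains $B(0,R_0)$ or misses it. In both cases $\mu(B(x,s))\le\alpha$. The remaining radii satisfy $s\ge r_0$ and $|s-\rho(x)|\le R_0$, so their $ds/s$-measure is at most $\log(1+2R_0/r_0)$. By \eqref{massformula}, \eqref{slope} holds, and Theorem \ref{thmB} applies.
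\end{proof}

\begin{proof}[{\bf Proof of Corollary \ref{corD}}]
We show that, for continuous $u$, the distances $d_u$ and $d_0$ are bi-Lipschitz equivalent if and only if $u\in\J$, quantitatively.

Let $u\in\J(\eta,C_*)$, with corresponding map $f$. By quasisymmetry, $d(f(x),f(y))^Q$ is comparable to $|f(B(x,d(x,y)))|$, hence to $\int_{B(x,d(x,y))}e^{Qu}$. By continuity of $u$, every point has a neighborhood in which $d_0(f(x),f(y))$ is comparable to $d_u(x,y)$, with constants depending only on $n,\eta,C_*$. Since both are length distances and $f$ is a homeomorphism, $f:(\Hn,d_u)\to(\Hn,d_0)$ is bi-Lipschitz.

Conversely, let $f$ be such a bi-Lipschitz homeomorphism. For $y$ near $x$, the distance $d(f(x),f(y))$ is uniformly comparable to $e^{u(x)}d(x,y)$. So $f$ is quasiconformal, and $J_f$ is comparable to $e^{Qu}$.

Statement i) now follows from Theorem \ref{thmA}. If $\Lambda_\mu$ is continuous, then \eqref{massformula} with $r\to0$ shows that $\mu$ has no atoms. So ii) follows from Corollary \ref{corC}.
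\end{proof}

\end{document}
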